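# Patterson's conjecture for convex cocompact and Anosov groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1993 Patterson conjectured that the divisor of the Selberg zeta function of a convex cocompact group $\Gamma$ is given by the cohomology of $\Gamma$ with coefficients in distributions supported on the limit set. We prove the conjecture, with the necessary correction of Bunke and Olbrich, for all rank one groups, all principal series, all finite-dimensional twists and all parameters. We also prove that distributions and hyperfunctions give the same cohomology. Both results extend to Anosov subgroups in any rank. There the zeta function depends on several complex variables and is locally the determinant of a finite complex that computes the cohomology.

## 1. Introduction

### 1.1. The conjecture

Let $G$ be a connected simple Lie group of real rank one with finite centre, and $P=MAN$ a minimal parabolic subgroup. Let $\Gamma\subset G$ be an infinite convex cocompact subgroup with limit set $\Lambda\subset G/P$. Torsion and cocompact lattices are allowed. Let $\sigma$ and $\varphi$ be finite-dimensional complex representations of $M$ and $\Gamma$.

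For $s\in\mathbb C\cong\mathfrak a_{\mathbb C}^*$, let $V(\sigma_s)\to G/P$ be the bundle induced by $man\mapsto a^{\rho-s}\sigma(m)$. Let $V_s$ be the $\Gamma$-module of distribution sections of $V(\sigma_s)\otimes\varphi$ supported on $\Lambda$.

An element $\gamma\in\Gamma$ of infinite order is conjugate in $G$ to some $m_\gamma a_\gamma\in MA_+$. Let $\ell(\gamma)$ be its translation length and $n_\gamma$ the index of $\langle\gamma\rangle$ in its centralizer in $\Gamma$. The Selberg zeta function is the meromorphic continuation of
$$
Z(s)=\exp\Big(-\sum_{[\gamma]}\frac{\operatorname{tr}\sigma(m_\gamma)\operatorname{tr}\varphi(\gamma)\,e^{-(s+\rho)\ell(\gamma)}}{n_\gamma\det(1-\operatorname{Ad}(m_\gamma a_\gamma)|_{\bar{\mathfrak n}})}\Big).\tag{1.1}
$$
Throughout, $[\gamma]$ runs over the conjugacy classes of elements of infinite order.

For compact quotients and trivial $\sigma,\varphi$, the space $H^0(\Gamma,V_s)$ is the space of first band Ruelle resonant states [GHW]. Arends and Hilgert [AH] describe it at the exceptional parameters, where the Poisson transform degenerates. They name noncompact quotients and higher rank as the remaining problems.

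At exceptional parameters, $H^0$ alone does not give the order of $Z$. For a closed surface of genus $g$ and $s=-\rho$, its dimension is $2g$ and the order is $2g-1$. Patterson's conjecture (see [BO4, §1.3]) is a correspondence without such exceptions. Put
$$\chi(V)=\sum_p(-1)^p\dim H^p(\Gamma,V),\qquad \chi_1(V)=\sum_p(-1)^p\,p\dim H^p(\Gamma,V).$$
He conjectured that $H^*(\Gamma,V_\lambda)$ is finite-dimensional, that $\chi(V_\lambda)=0$, and that $\operatorname{ord}_{s=\lambda}Z=-\chi_1(V_\lambda)$.

The last formula needs a correction, already for cocompact groups at $\lambda=0$ [BO4, §1.3]. Let $\mathcal O_\lambda V$ be the $\Gamma$-module of germs at $\lambda$ of holomorphic families $s\mapsto u_s\in V_s$. Put
$$V_{\lambda,k}=\mathcal O_\lambda V/(s-\lambda)^k\mathcal O_\lambda V,\qquad V_{\lambda,+}=\varinjlim_k V_{\lambda,k},$$
where the limit is taken along multiplication by $s-\lambda$. Bunke and Olbrich replace $V_\lambda=V_{\lambda,1}$ by $V_{\lambda,k}$ with $k$ large. Olbrich [Ol] works with $V_{\lambda,+}$.

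### 1.2. Previous results

- For cocompact $\Gamma$, the conjecture was proved by Bunke and Olbrich [BO1, BO2]. Deitmar [De] has a version for cocompact lattices in higher rank.
- For noncompact quotients, the best result I know is that of Bunke and Olbrich [BO4], which extends [BO3] and uses work of Patterson and Perry [PP]. It treats torsion-free subgroups of $\mathrm{SO}_0(1,n)$ with $\sigma$ and $\varphi$ trivial, and it uses hyperfunctions in place of distributions.
- Olbrich [Ol] computed the hyperfunction cohomology in many further cases, without proving a relation to $Z$. Both [BO4, §1.3] and [Ol, §1.2] predict that distributions and hyperfunctions give the same cohomology. This was known in degree zero and for cocompact groups.
- For torsion-free Anosov groups, Guedes Bonthonneau, Lefeuvre and Weich [GLW] constructed a resonance spectrum and continued multivariable dynamical zeta functions meromorphically. I know of no description of the divisors by group cohomology in that setting.

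### 1.3. New results

**Theorem A (Patterson's conjecture).** *Let $G,\Gamma,\sigma,\varphi$ be as in §1.1 and let $\lambda\in\mathbb C$.*

1. *The cohomology of $\Gamma$ with coefficients in $V_{\lambda,k}$, $V_{\lambda,+}$ or $\mathcal O_\lambda V$ is finite-dimensional, and $\chi(V_{\lambda,k})=0$ for every $k\ge1$.*
2. *Let $k$ be so large that $(s-\lambda)^k$ annihilates $H^*(\Gamma,\mathcal O_\lambda V)$. Then $\dim H^p(\Gamma,V_{\lambda,k})$ does not depend on $k$, and*
$$\operatorname{ord}_{s=\lambda}Z(s)=-\chi_1(V_{\lambda,k})=\chi(V_{\lambda,+})=-\chi(\mathcal O_\lambda V).$$
3. *The inclusions of $V_{\lambda,k}$ and $V_{\lambda,+}$ into their hyperfunction analogues induce isomorphisms on cohomology in all degrees.*

The proof uses only that the action is expanding along $\Lambda$, so we work in the following setting. An infinite word hyperbolic group $\Gamma$ acts smoothly on a closed Riemannian manifold $B$ of dimension $q\ge1$. Its boundary $\partial\Gamma$ is identified with a subset $\Lambda\subset B$ by an equivariant homeomorphism. We are given a finite-dimensional real vector space $\mathfrak a$ and a smooth cocycle $\beta:\Gamma\times B\to\mathfrak a$, so that $\beta(\gamma\gamma',x)=\beta(\gamma,\gamma'x)+\beta(\gamma',x)$. We make two assumptions.

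**(H1)** There are $C,\epsilon>0$ such that $\|Dg(g^{-1}x)\|\le Ce^{-\epsilon|g|}$ whenever $g\in\Gamma$ lies on a geodesic ray from $1$ to $x\in\Lambda$.

**(H2)** There is $\varrho\in\mathfrak a^*$ with $|\det D\gamma(x)|=e^{-\varrho(\beta(\gamma,x))}$.

Condition (H2) can always be met by adding the logarithmic Jacobian as a component of $\beta$.

The main example is a $P$-Anosov subgroup of a semisimple group $G$, acting on $B=G/P$. Condition (H1) is the expansion property in the characterization of Anosov subgroups by Kapovich, Leeb and Porti [KLP, §1]. We take a $K$-invariant metric, the $\mathfrak a_P$-valued Iwasawa cocycle $\beta$, and $\varrho=2\rho_P$. In rank one, the Anosov subgroups are the convex cocompact ones.

Let $E\to B$ be any smooth $\Gamma$-equivariant complex vector bundle. For $\lambda\in\mathfrak a^*_{\mathbb C}$, let $E_\lambda$ be $E$ with the action $E_x\to E_{\gamma x}$ multiplied by $e^{-\lambda(\beta(\gamma,x))}$. Let $V_\lambda$ be the module of distribution sections of $E_\lambda$ supported on $\Lambda$, and define $\mathcal O_\lambda V$ as before. It is a module over the ring $\mathcal O_\lambda$ of holomorphic germs.

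If $\gamma$ has infinite order and attracting fixed point $\gamma^+\in\Lambda$, put $\ell(\gamma)=\beta(\gamma,\gamma^+)$. Define
$$
w_\lambda(\gamma)=\frac{e^{-\lambda(\ell(\gamma))}\operatorname{tr}(\gamma|E_{\gamma^+})}{|\det(1-D\gamma(\gamma^+)^{-1})|},\qquad Z(\lambda)=\exp\Big(-\sum_{[\gamma]}\frac{w_\lambda(\gamma)}{n_\gamma}\Big).\tag{1.2}
$$

**Theorem B.** *Assume (H1) and (H2). Then $Z$ extends meromorphically to $\mathfrak a_{\mathbb C}^*$. Around every $\lambda_0$ there are a ball $U$ and a bounded cochain complex $(\mathbb C^{n_\bullet},\bar d_\lambda)$, holomorphic in $\lambda\in U$ and exact for generic $\lambda$, with the following properties.*

1. *For every $\lambda\in U$ it computes $H^*(\Gamma,V_\lambda)$. In particular this cohomology is finite-dimensional and $\chi(V_\lambda)=0$.*
2. *The complex of germs $(\mathcal O_{\lambda_0}^{n_\bullet},\bar d)$ computes the $\mathcal O_{\lambda_0}$-modules $H^*(\Gamma,\mathcal O_{\lambda_0}V)$.*
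3. *On $U$, the function $Z$ is the determinant of this complex (defined in §2) times a nowhere vanishing holomorphic function.*

*Consequently, if $\mathfrak p\subset\mathcal O_{\lambda_0}$ is the ideal of an irreducible hypersurface germ, then*
$$\operatorname{ord}_{\mathfrak p}Z=\sum_p(-1)^{p+1}\operatorname{length}H^p(\Gamma,\mathcal O_{\lambda_0}V)_{\mathfrak p}.\tag{1.3}$$

**Theorem C.** *Assume (H1), and suppose that $B$, $E$ and the actions are real analytic. Then the inclusion of the distribution sections of $E$ supported on $\Lambda$ into the hyperfunction sections supported on $\Lambda$ induces an isomorphism on $H^*(\Gamma,\cdot)$.*

Section 8 gives two applications. In rank one, we express the divisors of twisted Selberg zeta functions through poles of Eisenstein series. In higher rank, we show that $Z$ is entire for Zariski dense Hitchin groups and relate its zeros to invariant distributions on the limit curve. Groups with cusps are not treated.

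### 1.4. Method

We construct a chain map of the Rips complex that depends smoothly on a boundary point $x$ and pushes every simplex towards $x$. It is chain homotopic to the identity. On cochains with values in distributions it acts as a transfer operator with small essential spectrum, which gives finiteness. A Lefschetz formula then identifies the logarithmic derivative of $Z$ with that of a determinant.

Several ingredients have precedents. Averaged pushing along geodesics appears in Mineyev's work [Mi]. Section 5 adapts ideas of Ruelle [Ru] and of Baladi and Tsujii [BT]. The link between closed orbits, traces of chain homotopies and torsion is in the spirit of Geoghegan and Nicas [GN] and of Chaubet and Dang [CD]. We prove the versions that we need.

In §§3–7, the letters $\sigma,\tau$ denote simplices.

## 2. Determinants of complexes

We write $\operatorname{str}=\sum_p(-1)^p\operatorname{tr}_p$. If $A$ and $A'$ have opposite odd degrees, then $\operatorname{str}(AA')=-\operatorname{str}(A'A)$. Hence, if $\partial$ and $S$ have opposite odd degrees and $X$ has degree zero,
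$$\operatorname{str}\big((X\partial-\partial X)S\big)=\operatorname{str}\big((\partial S+S\partial)X\big)=-\operatorname{str}\big(S(X\partial-\partial X)\big).\tag{2.1}$$

Let $(\mathbb K^{n_\bullet},\partial)$ be a bounded exact complex over a field, with $\partial$ of degree $1$ or $-1$. Write $\partial=g\partial_0g^{-1}$, where $g=(g_p)$ is invertible of degree zero and $\partial_0$ is a fixed direct sum of identity maps $\mathbb K\to\mathbb K$. The *determinant* of the complex is
$$\Delta=\prod_p(\det g_p)^{(-1)^{p+1}}.$$
It is well defined up to sign, because an automorphism of an exact complex has alternating determinant $1$.

**Lemma 2.1.**

(a) *Let $'$ be a derivation of $\mathbb K$, applied entrywise. Then $\partial'=X\partial-\partial X$ for some $X$ of degree zero with $\operatorname{str}X=-\Delta'/\Delta$. If $\partial\kappa+\kappa\partial=1$, then $\operatorname{str}(\partial'\kappa)=-\Delta'/\Delta$.*

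(b) *Suppose that $\partial$ has entries in a principal ideal domain $\mathcal R\subset\mathbb K$. Then $(\mathcal R^{n_\bullet},\partial)$ is isomorphic to a direct sum of complexes $\mathcal R\xrightarrow{f_i}\mathcal R$ with $f_i\neq0$. If the target of $f_i$ has degree $p_i$, then the homology in degree $p$ is $\bigoplus_{p_i=p}\mathcal R/f_i$, and $\Delta=\prod_if_i^{(-1)^{p_i+1}}$ up to a unit of $\mathcal R$.*

*Proof.* For (a), take $X=g'g^{-1}$ and use (2.1). Part (b) follows from the Smith normal form. ∎

## 3. Pushing chains towards the boundary

### 3.1. Preliminaries

We use standard facts on hyperbolic groups from [BH, CDP]. Let $d$ be the word metric and $N(g,r)$ the closed ball in $\Gamma$. Fix an integer $\delta\ge1$ with two properties. First, in any geodesic triangle, possibly with ideal corners, each vertex of one side is within $\delta$ of a vertex of another side. Second,
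$$d(a,b)+d(u,v)\le\max\{d(a,u)+d(b,v),\,d(a,v)+d(b,u)\}+\delta .$$
We also use the following facts.

**(G1)** If two rays $c,c'$ have the same endpoint, then $\sup_jd(c(j),c'(j))$ is bounded in terms of $d(c(0),c'(0))$.

**(G2)** There is $r_0$ such that, for every $L$, every point of $\partial\Gamma$ has a neighbourhood $W$ with $d(c(L),c'(L))\le r_0$ for all rays $c,c'$ from $1$ to points of $W$.

If $g$ is within $r$ of a ray from $1$ to $x$, then (H1) and the chain rule give
$$\|Dg(g^{-1}x)\|\le C_re^{-\epsilon|g|}.\tag{3.1}$$
Apply this to the powers of an element $\gamma$ of infinite order. It shows that $D\gamma(\gamma^+)$ has spectral radius at most $e^{-\epsilon\|\gamma\|}<1$, where $\|\gamma\|=\lim|\gamma^n|/n$. Applying this to $\gamma^{-1}$ as well gives a converse:

**(G3)** If $\gamma\in\Gamma$ fixes $x\in\Lambda$ and $\|D\gamma(x)\|<1$, then $\gamma$ has infinite order and $x=\gamma^+$.

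A shortest element of a conjugacy class satisfies $|\gamma|\le\|\gamma\|+\text{const}$. So for $\lambda$ in a bounded set $W$ and $s\geq 0$, all but finitely many classes satisfy
$$|w_{\lambda+s\varrho}(\gamma)|\le e^{C_W|\gamma|-sq\epsilon\|\gamma\|}.$$
Thus the series (1.2) converges absolutely and uniformly on $W+s\varrho$ for large $s$. Its domain of absolute convergence is convex.

### 3.2. The Rips complex

Let $K$ be the simplicial complex whose simplices are the nonempty subsets of $\Gamma$ of diameter at most $8\delta$. For $Y\subset\Gamma$, let $K_Y$ be the full subcomplex on $Y$. Let $C_\bullet(\cdot)$ denote oriented chains with complex coefficients.

An operator on chains has *propagation at most $D$* if, whenever $\tau$ appears in the image of $\sigma$, all vertices of $\tau$ are within $D$ of all vertices of $\sigma$.

**Lemma 3.1.** *Let $Y\subset\Gamma$ be $3\delta$-quasiconvex.*

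(a) *For $o\in Y$ and $0\le r\le\infty$, the complex $K_{Y\cap N(o,r)}$ is contractible.*

(b) *Let a torsion-free subgroup of $\Gamma$ preserve $Y$. Let $\Phi$ be an equivariant chain map of $C_\bullet(K_Y)$, of propagation at most $D$, that induces zero on $H_0$. Then $\Phi=\partial S+S\partial$ for an equivariant $S$ whose propagation is bounded in terms of $D$, $\delta$ and $\dim K$.*

*Proof.* (a) This is Rips' argument. It suffices to contract $K_J$ inside $K_{Y\cap N(o,r)}$ for every finite $J\subset Y\cap N(o,r)$. Let $v\in J$ be farthest from $o$. If $d(v,o)\le4\delta$, then $J$ is a simplex.

Otherwise take $v_1\in[v,o]$ with $d(v,v_1)=4\delta$, and $v'\in Y$ with $d(v_1,v')\le3\delta$. Then $d(v',o)<d(v,o)$. If $w\in J$ and $d(w,v)\le8\delta$, the four-point inequality gives $d(w,v_1)\le5\delta$, so $d(w,v')\le8\delta$. Hence the simplicial map that replaces $v$ by $v'$ is contiguous to the inclusion. It decreases $\sum_{w\in J}d(w,o)$, so induction finishes the proof.

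(b) The subgroup acts freely on simplices. Define $S$ by induction on dimension, on one simplex $\sigma$ in each orbit. The chain $\Phi\sigma-S\partial\sigma$ is a reduced cycle in a ball of controlled radius about a vertex of $\sigma$. By (a) it bounds a chain $S\sigma$ of $K_Y$ in the same ball. ∎

The complex $K$ is finite-dimensional and contractible. It has finitely many orbits of simplices, and the stabilizers $\Gamma_\sigma$ are finite. So $C_\bullet=C_\bullet(K)$ is a finite resolution of $\mathbb C$ by finitely generated projective $\mathbb C\Gamma$-modules, and $\operatorname{Hom}_\Gamma(C_\bullet,V)$ computes $H^*(\Gamma,V)$.

Fix a set $\Sigma_p$ of oriented representatives of the orbits of $p$-simplices, each containing the vertex $1$. Put $\Sigma=\bigcup_p\Sigma_p$.

### 3.3. The chain map

Let $R$ be the ring of germs along $\Lambda$ of smooth functions on $B$, with the action $\gamma\cdot a=a\circ\gamma^{-1}$. The support of $a\in R$ is the compact set of points of $\Lambda$ at which its germ is nonzero. Every neighbourhood of this set in $B$ contains the support of a representative of $a$.

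A *chain operator* is a $\Gamma$-equivariant $R$-linear map $A$ of $R\otimes C_\bullet$ of some fixed degree. Write $\langle A\sigma,\tau\rangle\in R$ for its coefficients. We say that *$\tau$ occurs in $A\sigma$ at $x$* if $x$ is in the support of this coefficient. Every chain operator has finite propagation.

**Proposition 3.2.** *There is $r$ such that, for every integer $L\geq 1$, there is a chain operator $F$ of degree zero with the following properties.*

(a) *$\partial F=F\partial$, and $1-F=\partial h+h\partial$ for a chain operator $h$ of degree one.*

(b) *If $\tau$ occurs in $F\sigma$ at $x$, and $c$ is a ray from a vertex of $\sigma$ to $x$, then $\tau\subset N(c(L),r)$.*

*Proof.* By (G2) and a partition of unity, there are $\phi_g\in R$ for $g\in\Gamma$, almost all zero, with $\sum_g\phi_g=1$ and the following property. If $x\in\operatorname{supp}\phi_g$, then $d(g,c(L))\le r_0$ for all rays $c$ from $1$ to $x$. Put
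$$\phi_{\sigma,g}=\frac1{\#\sigma}\sum_{v\in\sigma}v\cdot\phi_{v^{-1}g}.$$
Then $\sum_g\phi_{\sigma,g}=1$ and $\gamma\cdot\phi_{\sigma,g}=\phi_{\gamma\sigma,\gamma g}$. By (G1) there is $r_1$, independent of $L$, such that any two rays $c,c'$ from vertices of $\sigma$ to $x$ satisfy $d(c(L),c'(L))\le r_1$, and such that $d(g,c(L))\le r_1$ whenever $x\in\operatorname{supp}\phi_{\sigma,g}$.

Choose a basis of the reduced cycles of $K$ adapted to the filtration by the balls $N(1,j)$. By Lemma 3.1(a), we obtain a linear map $s_1$ on reduced cycles with $\partial s_1z=z$, such that $s_1z$ lies in every ball about $1$ that contains $z$. Put $s_g=gs_1g^{-1}$ and extend it $R$-linearly. Define
$$Fv=\sum_g\phi_{v,g}\,g\quad\text{for vertices }v,\qquad F\sigma=\sum_g\phi_{\sigma,g}\,s_g(F\partial\sigma)\quad\text{if }\dim\sigma\ge1.$$
By induction, $F$ is an equivariant chain map that preserves the augmentation.

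We show by induction that (b) holds in degree $p$ with radius $(3p+1)r_1$. This is clear for $p=0$. For $p\geq1$, the germ of $F\partial\sigma$ at $x$ lies in $N(c(L),(3p-1)r_1)$. So it lies in $N(g,3pr_1)$ for each $g$ that contributes at $x$. Its filling by $s_g$ lies in that same ball, which is contained in $N(c(L),(3p+1)r_1)$. Thus $r=(3\dim K+1)r_1$ works.

Finally, $R\otimes C_\bullet$ is a projective resolution of $R$ over the crossed product $R\rtimes\Gamma$. Both $F$ and $1$ lift the identity of $R$, so they are homotopic. ∎

Fix $\theta\in(0,\frac12)$. Its size is specified in §5.2, in terms of data that do not involve $L$. Call a chain operator $A$ *expanding* if
$$\sigma,\tau\in\Sigma\ \text{ and }\ \gamma\tau\text{ occurs in }A\sigma\text{ at }x\quad\Longrightarrow\quad\|D\gamma(\gamma^{-1}x)\|<\theta.\tag{3.2}$$
By (3.1) and Proposition 3.2(b), $F$ is expanding when $L$ is large. **Fix such an $L\ge r+2\delta+1$, and fix $F$ and $h$.**

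By the chain rule, $F^n$ satisfies (3.2) with $\theta^n$ in place of $\theta$. For the same reason, if $A$ is any chain operator, then $F^mA$ is expanding for large $m$.

## 4. A Lefschetz formula

For $g\in\Gamma$, define $b(g)\in C^\infty(B,\mathfrak a)$ by $b(g)(x)=\beta(g,g^{-1}x)$. For a simplex $\sigma$, let $b(\sigma)$ be the mean of $b$ over its vertices. The cocycle identity gives
$$b(\gamma\sigma)=b(\gamma)+\gamma\cdot b(\sigma).\tag{4.1}$$
Fix $\nu\in\mathfrak a^*$. By (4.1), the formula
$$\langle\eta\sigma,\tau\rangle=-\nu\big(b(\tau)-b(\sigma)\big)\langle\partial\sigma,\tau\rangle$$
defines a chain operator $\eta$ of degree $-1$. Fix $m$ larger than the propagation of $h$, and so large that $F^mh\eta$ is expanding.

For $A$ of degree zero and $\gamma$ of infinite order, put
$$\mathcal L_\gamma(A)=\sum_{\sigma\bmod\langle\gamma\rangle}(-1)^{\dim\sigma}\langle A\sigma,\gamma\sigma\rangle(\gamma^+).$$
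The sum runs over the $\langle\gamma\rangle$-orbits of simplices of $K$. Its terms do not depend on orientations.

**Proposition 4.1.** *For $n\ge m$, the sum $\mathcal L_\gamma(F^nh\eta)$ has finitely many nonzero terms. For fixed $\gamma$, it vanishes when $n$ is large. For all $\gamma$ outside finitely many conjugacy classes,*
$$\sum_{n\ge m}\mathcal L_\gamma(F^nh\eta)=-\nu(\ell(\gamma)).$$

*Proof.* Evaluate all coefficients at $\gamma^+$. Then $F,h,\eta$ become linear maps of $C_\bullet$ that commute with $\gamma$.

*Step 1: reduction to a finite complex.* Let $\mathcal X$ be the set of vertices on geodesic lines from $\gamma^-$ to $\gamma^+$. Put $\operatorname{ht}(v)=d(v,\mathcal X)$ and $\operatorname{ht}(\sigma)=\max_{v\in\sigma}\operatorname{ht}(v)$.

Let $c$ be a ray from $v$ to $\gamma^+$, and let $a\in\mathcal X$ be nearest to $v$. There is a ray from $a$ to $\gamma^+$ inside $\mathcal X$. The point $c(L)$ is within $\delta$ of this ray or of $[v,a]$. Hence
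$$\operatorname{ht}(c(L))\le\max\{\delta,\ \operatorname{ht}(v)-L+2\delta\}.$$
By Proposition 3.2(b), every $\tau$ that appears in $F\sigma$ satisfies
$$\operatorname{ht}(\tau)\le\max\{r+\delta,\ \operatorname{ht}(\sigma)-1\}.\tag{4.2}$$
By the choice of $m$, the same bound holds for $F^nh$ and $F^nh\eta$ when $n\ge m$.

Let $Y=\{v:\operatorname{ht}(v)\le r+\delta\}$. Slim triangles with a corner at $\gamma^+$ show that $\mathcal X$ is $\delta$-quasiconvex. Slim quadrilaterals then show that $Y$ is $3\delta$-quasiconvex. Also, $Y$ consists of finitely many $\langle\gamma\rangle$-orbits.

By Lemma 3.1(a), $\mathcal P=C_\bullet(K_Y)$ is therefore a finite free resolution of $\mathcal R/(1-t)$ over $\mathcal R=\mathbb C[t,t^{-1}]$, where $t$ acts as $\gamma$. It is preserved by $\eta$, by $F$, and by $F^nh$ for $n\ge m$. By (4.2), simplices outside $K_Y$ do not contribute to $\mathcal L_\gamma(F^nh\eta)$. Hence
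$$\mathcal L_\gamma(F^nh\eta)=\text{the coefficient of }t\text{ in }\operatorname{str}_{\mathcal R}(F^nh\eta\,|\,\mathcal P).$$

*Step 2: $\eta$ is a commutator.* Choose an $\mathcal R$-basis $(\sigma_j)$ of $\mathcal P$ consisting of simplices. Put $\mu=-\nu(\ell(\gamma))$ and $f(\sigma)=-\nu(b(\sigma)(\gamma^+))$. By (4.1), $f(\gamma\sigma)=f(\sigma)+\mu$. So, as matrices,
$$\eta=\mu\,t\frac{d\partial}{dt}+f_0\partial-\partial f_0,\qquad f_0=\operatorname{diag}(f(\sigma_j)).$$
Over the field $\mathbb C((t))$ the complex $\mathcal P$ becomes exact. By Lemma 2.1(b), its determinant is a monomial times $(1-t)^{-1}$. Lemma 2.1(a), applied to the derivation $t\,d/dt$, gives a matrix $X$ over $\mathbb C((t))$ with
$$\eta=X\partial-\partial X,\qquad-\operatorname{str}X=\frac{\mu t}{1-t}+\text{constant}.\tag{4.3}$$

*Step 3: telescoping.* By (2.1), for $n\ge m$,
$$\operatorname{str}(F^nh\eta)=-\operatorname{str}\big((F^n-F^{n+1})X\big).$$
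If $\gamma^k\sigma_i$ appears in $F^n\sigma_j$, then (3.2) for $F^n$ gives $\|D\gamma(\gamma^+)^k\|\le C_\gamma\theta^n$. The matrix $D\gamma(\gamma^+)$ is invertible with spectral radius less than $1$. So the smallest such $k$ tends to $+\infty$ with $n$. In other words, $F^n\to0$ in the $t$-adic topology. This proves the second assertion, and it gives
$$\sum_{n\ge m}\operatorname{str}(F^nh\eta)=-\operatorname{str}(F^mX).$$

By Lemma 3.1(b), $1-F^m=\partial S+S\partial$ on $\mathcal P$, where $S$ is $\mathcal R$-linear and has propagation bounded independently of $\gamma$. By (2.1),
$$-\operatorname{str}(F^mX)=-\operatorname{str}X-\operatorname{str}(S\eta).$$
The coefficient of $t$ in $\operatorname{str}(S\eta)$ vanishes unless $\gamma$ moves some vertex by at most a constant independent of $\gamma$. That happens for only finitely many conjugacy classes. For all other classes, (4.3) shows that the coefficient of $t$ is $\mu$. ∎

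## 5. Transfer operators and finiteness

### 5.1. The action on cochains

Let $\pi$ be the action of $\Gamma$ on sections of $E$, and put
$$\mathcal C^p=\operatorname{Hom}_\Gamma(C_p,V_0)\subset V_0^{\Sigma_p}.$$
By (4.1), the substitution $v(\sigma)=e^{\lambda(b(\sigma))}u(\sigma)$ identifies $\operatorname{Hom}_\Gamma(C_p,V_\lambda)$ with $\mathcal C^p$.

Distributions supported on $\Lambda$ form an $R$-module. So a chain operator $A$ acts on cochains by precomposition. After the substitution, the action is
$$(A_\lambda v)(\sigma)=\sum_{\tau\in\Sigma}\sum_{\gamma\in\Gamma}\frac{\langle A\sigma,\gamma\tau\rangle}{|\Gamma_\tau|}\,e^{-\lambda(b(\gamma\tau)-b(\sigma))}\,\pi(\gamma)v(\tau),\qquad\sigma\in\Sigma.\tag{5.1}$$
This is a finite sum, and $(AA')_\lambda=A'_\lambda A_\lambda$. The formula averages over stabilizers. It therefore sends any tuple of distributions supported on $\Lambda$ to an equivariant cochain.

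Put $d_\lambda=\partial_\lambda$ and $T_\lambda=F_\lambda$. The complex $(\mathcal C^\bullet,d_\lambda)$ computes $H^*(\Gamma,V_\lambda)$. On it we have
$$d_\lambda T_\lambda=T_\lambda d_\lambda,\qquad d_\lambda h_\lambda+h_\lambda d_\lambda=1-T_\lambda,\qquad\eta_\lambda=\dot d_\lambda.\tag{5.2}$$
Here and below, a dot denotes the derivative in $\lambda$ in the direction $\nu$.

Now let $A$ be expanding and of degree zero. Choose representatives of the germs in (5.1) so that, at every point $y$ in the support of a coefficient of $\pi(\gamma)$,
$$\|D\gamma(\gamma^{-1}y)\|<\theta,\qquad\operatorname{dist}(\gamma^{-1}y,\Lambda)\ge2\operatorname{dist}(y,\Lambda).\tag{5.3}$$
This is possible for the following reason. If $x$ is in the support of the germ, then $\gamma$ is $\frac12$-Lipschitz near $\gamma^{-1}x\in\Lambda$ and preserves $\Lambda$. So (5.3) holds for all $y$ near $x$. With these choices, (5.1) defines $A_\lambda$ on all of $\mathcal D'(B,E)^{\Sigma_p}$.

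### 5.2. Fourier decomposition

Choose finitely many charts of $B$ with values in $\mathbb T^q=\mathbb R^q/\mathbb Z^q$, over which $E$ is trivial. Choose real smooth functions $\chi_i$, compactly supported in these charts, with $\sum\chi_i^2=1$. The maps $Ju=(\chi_iu)_i$ and $J'(u_i)=\sum\chi_iu_i$ exhibit $\mathcal D'(B,E)^{\Sigma_p}$ as a retract of a space $\mathcal D'(\mathbb T^q)^{M_p}$. Put $\hat A_\lambda=JA_\lambda J'$.

The entries of $\hat A_\lambda$ are finite sums of operators
$$u\mapsto a_\lambda\cdot(u\circ\psi).\tag{5.4}$$
Here $\psi$ is some $\gamma^{-1}$ written in charts. The function $a_\lambda$ is smooth, entire in $\lambda$, and supported in a fixed compact subset of the domain of $\psi$.

We take $\theta$ so small that the first condition in (5.3) implies, on the relevant supports,
$$|(D\psi)^{\mathsf T}\xi|\ge4|\xi|\quad\text{for all }\xi\in\mathbb R^q,\qquad\varrho\big(b(\gamma\tau)-b(\sigma)\big)\ge1.\tag{5.5}$$
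The first requirement depends only on the charts. The second follows from (4.1) and $\varrho(b(\gamma))\ge-q\log\theta$, and it depends only on the finitely many functions $b(\sigma)$ with $\sigma\in\Sigma$.

Give $k\in\mathbb Z^q$ the level $0$ if $k=0$, and the level $j$ if $2^{j-1}\le|k|<2^j$. For $N\ge1$ we use the Sobolev norm
$$\|u\|_{H^{-N}}^2=\sum_k4^{-N\operatorname{lev}(k)}|\hat u(k)|^2.$$
Write $\hat A_\lambda=A^\uparrow_\lambda+A^0_\lambda$, where $A^\uparrow_\lambda$ consists of the Fourier matrix entries that strictly raise the level.

**Lemma 5.1.** *The operator $A^0_\lambda$ is smoothing, and it is entire in $\lambda$ in the trace norm of each $H^{-N}$. Moreover,*
$$\|A^\uparrow_\lambda\|_{H^{-N}}\le\frac{\|\hat A_\lambda\|_{L^2}}{2^N-1}.$$

*Proof.* The entry of (5.4) from frequency $l$ to frequency $k$ is
$$\int a_\lambda(x)\,e^{2\pi i(l\cdot\psi(x)-k\cdot x)}\,dx.$$
If $\operatorname{lev}k\le\operatorname{lev}l$, then $|k|\le2|l|$, so $|(D\psi)^{\mathsf T}l-k|\ge2|l|$. Integration by parts bounds the entry by $C_j(1+|k|+|l|)^{-j}$ for every $j$, locally uniformly in $\lambda$. This proves the first statement.

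Let $P_j$ be the projection onto level $j$. Then $A_\lambda^\uparrow=\sum_{i\ge1}\sum_jP_{j+i}\hat A_\lambda P_j$. By orthogonality, the inner sum has norm at most $2^{-Ni}\|\hat A_\lambda\|_{L^2}$ on $H^{-N}$. ∎

### 5.3. The finite complex

Fix $\lambda_0$ and a bounded neighbourhood of it. By Lemma 5.1, there is $N_0$ with $\|T^\uparrow_\lambda\|_{H^{-N}}<\frac12$ for all $N\ge N_0$, all $\lambda$ in the neighbourhood, and all degrees. By the analytic Fredholm theorem, the spectrum of $\hat T_\lambda$ in $\{|z|>\frac12\}$ consists of isolated eigenvalues of finite multiplicity. We need three facts about it.

*(i) The resolvent and the generalized eigenspaces do not depend on $N\ge N_0$.* Indeed, suppose that $u\in H^{-N}$ and $(z-\hat T_\lambda)u=f\in H^{-N_0}$. Then
$$u=(z-T_\lambda^\uparrow)^{-1}(f+T^0_\lambda u)\in H^{-N_0}.$$

From now on we identify $\mathcal C^p$ with $J\mathcal C^p$. The subspace $\mathcal C^p_N=\mathcal C^p\cap H^{-N}$ is closed in $H^{-N}$, and the operators (5.1) are bounded between these subspaces.

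*(ii) The resolvent preserves $\mathcal C_N^\bullet$ and commutes with $d_\lambda$ there.* For large $|z|$ this follows from the Neumann series. It extends to the rest of the resolvent set in $\{|z|>\frac12\}$ by analytic continuation.

*(iii) The generalized eigenspaces lie in $\mathcal C^p$.* An element $u$ of such a space can be written, for every $n$, as $u=\hat T_\lambda^nu_n=JT_\lambda^nJ'u_n$ with $u_n$ in the same space. By (5.3), every element of the range of $T_\lambda^n$ is supported within $C2^{-n}$ of $\Lambda$. So $J'u$ is supported on $\Lambda$. The same holds for $J'u_1$. Hence $u=JT_\lambda J'u_1\in\mathcal C^p$, by the remark after (5.1).

Choose a small circle $|z-1|=\varepsilon$ and a ball $U$ about $\lambda_0$ such that the circle avoids the spectrum for all $\lambda\in U$ and all degrees. Put
$$\Pi_\lambda=\frac1{2\pi i}\oint(z-\hat T_\lambda)^{-1}dz,\qquad G_\lambda=\frac1{2\pi i}\oint(z-\hat T_\lambda)^{-1}\frac{dz}{z-1}.$$
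Then $\Pi_\lambda$ is a projection of finite rank, and $(1-\hat T_\lambda)G_\lambda=1-\Pi_\lambda$. After shrinking $U$, choose holomorphic frames $I_\lambda:\mathbb C^{n_p}\to\operatorname{ran}\Pi_\lambda\subset\mathcal C^p$.

We now drop $\lambda$ from the notation. Put
$$Q=I^{-1}\Pi,\qquad \bar d=QdI,\qquad \bar T=QTI.$$
By (ii), (iii) and (5.2), we have on $\mathcal C^\bullet$
$$dI=I\bar d,\qquad Qd=\bar dQ,\qquad QI=1,\qquad1-IQ=d(hG)+(hG)d.\tag{5.6}$$
Thus $(\mathcal C^\bullet,d_\lambda)$ is homotopy equivalent to $(\mathbb C^{n_\bullet},\bar d_\lambda)$.

By the Banach–Steinhaus theorem, a holomorphic family of distributions is locally bounded in some $H^{-N}$. It is then holomorphic with values in that space. All maps in (5.6) are holomorphic on every $\mathcal C_N^\bullet$ with $N\ge N_0$. So (5.6) also gives an $\mathcal O_{\lambda_0}$-linear homotopy equivalence
$$\operatorname{Hom}_\Gamma(C_\bullet,\mathcal O_{\lambda_0}V)\simeq(\mathcal O_{\lambda_0}^{n_\bullet},\bar d).\tag{5.7}$$

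It remains to prove generic exactness. Let $\mathcal S\subset\mathfrak a_{\mathbb C}^*$ be the set where $1$ is an eigenvalue of $\hat T_\lambda$ in some degree. Locally it is the zero set of $\det(1-\bar T)$, so it is analytic.

Let $W$ be a ball. By (5.5), the coefficients of $\hat T_{\lambda+s\varrho}$ tend to $0$ in $C^\infty$ as $s\to+\infty$, uniformly for $\lambda\in W$. Fix $\Omega=W+s\varrho$ with $s$ large. On $\Omega$, both $\hat T_\lambda$ and $T_\lambda^\uparrow$ have norm less than $\frac12$ on $H^{-1}$. By (i), $\Omega$ does not meet $\mathcal S$.

Hence $\mathcal S$ is a proper analytic subset of $\mathfrak a^*_{\mathbb C}$. The map
$$\bar\kappa=Qh(1-T)^{-1}I=QhI(1-\bar T)^{-1}$$
is therefore meromorphic on $U$, and it satisfies $\bar d\bar\kappa+\bar\kappa\bar d=1$. This proves generic exactness and parts 1 and 2 of Theorem B.

## 6. The zeta function is the determinant

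Let $\Delta$ be the determinant of $(\mathbb C^{n_\bullet},\bar d)$ over the field of meromorphic functions on $U$. Let $A=F^mh\eta$, as in §4. On cochains, $A_\lambda=\dot d\,h\,T^m$. For $\lambda\notin\mathcal S$, define
$$\Theta(\lambda)=\operatorname{str}\big[\hat A(1-\hat T)^{-1}-A^\uparrow(1-T^\uparrow)^{-1}\big].$$
The trace is taken on $H^{-N}$ with $N$ large. The operator in brackets is of trace class, by Lemma 5.1 and the resolvent identity. Its trace is the sum of its diagonal Fourier entries, so it does not depend on $N$. We compute $\Theta$ in two ways.

**Lemma 6.1.** *On $U$, the function $\Theta+\dot\Delta/\Delta$ extends holomorphically.*

*Proof.* Write $\equiv$ for equality modulo holomorphic functions on $U$. We have
$$(1-\hat T)^{-1}=G+I(1-\bar T)^{-1}Q,\qquad G=\big(1-\hat T(1-\Pi)\big)^{-1}-\Pi.$$
The family $\hat T(1-\Pi)-T^\uparrow$ is holomorphic in trace norm. Hence so is $\hat AG-A^\uparrow(1-T^\uparrow)^{-1}$.

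Put $\kappa=hT^m(1-T)^{-1}$ on $\mathcal C^\bullet$, so that $d\kappa+\kappa d=T^m$. Then
$$\Theta\equiv\operatorname{str}\big(Q\hat AI(1-\bar T)^{-1}\big)=\operatorname{str}(Q\dot d\kappa I).$$
Differentiating $Qd=\bar dQ$ gives $Q\dot d=\dot{\bar d}Q+\bar d\dot Q-\dot Qd$. Also,
$$\operatorname{str}(\bar d\dot Q\kappa I)=-\operatorname{str}(\dot Q\kappa I\bar d)=-\operatorname{str}(\dot Q\kappa dI).$$
Therefore
$$\Theta\equiv\operatorname{str}(\dot{\bar d}\,Q\kappa I)-\operatorname{str}(\dot QT^mI)\equiv\operatorname{str}(\dot{\bar d}\,\bar\kappa).$$
The last step uses that $\bar\kappa-Q\kappa I=\sum_{j<m}QhT^jI$ is holomorphic. By Lemma 2.1(a), $\operatorname{str}(\dot{\bar d}\,\bar\kappa)=-\dot\Delta/\Delta$. ∎

**Lemma 6.2.** *If the number $s$ in the definition of $\Omega$ is large enough, then $\Theta+\dot Z/Z$ agrees on $\Omega$ with an entire function.*

*Proof.* On $\Omega$, the series $\sum_n\big(\hat A\hat T^n-A^\uparrow(T^\uparrow)^n\big)$ converges in the trace norm of $H^{-1}$. The operator $A^\uparrow(T^\uparrow)^n$ raises the level, so its diagonal is zero. Writing $\operatorname{tr}^\flat$ for the sum of the diagonal Fourier entries, we get
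$$\Theta=\sum_{n\ge0}\sum_p(-1)^p\operatorname{tr}_p^\flat(\hat A\hat T^n).$$

The entries of $\hat A\hat T^n=JA_\lambda T_\lambda^nJ'$ are again sums of operators (5.4) with $\psi$ expanding. For such an operator, $x\mapsto\psi(x)-x\in\mathbb T^q$ is a local diffeomorphism near the support of $a$. So it pushes $a\,dx$ forward to a smooth density. Fourier inversion at $0$ gives
$$\sum_k\int a(x)e^{2\pi ik\cdot(\psi(x)-x)}dx=\sum_{\psi(x)=x}\frac{a(x)}{|\det(1-D\psi(x))|}.$$

Expand $A_\lambda T_\lambda^n$ using (5.1). Each term involves a product $\gamma=\gamma_0\cdots\gamma_n$. Suppose that $x$ is fixed by $\gamma$ and lies in the support of that term. By (5.3),
$$\operatorname{dist}(x,\Lambda)\ge2^{n+1}\operatorname{dist}(x,\Lambda),\qquad \|D\gamma(x)\|<1.$$
So $x\in\Lambda$. By (G3), $\gamma$ has infinite order and $x=\gamma^+$.

In a diagonal term, the exponential factors multiply to $e^{-\lambda(b(\gamma\sigma)-b(\sigma))}$. At $\gamma^+$ this equals $e^{-\lambda(\ell(\gamma))}$. Since $\sum\chi_i^2=1$, we obtain
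$$\operatorname{tr}^\flat_p(\hat A\hat T^n)=\sum_{\gamma\text{ of infinite order}}w_\lambda(\gamma)\sum_{\sigma\in\Sigma_p}\frac{\langle F^nA\sigma,\gamma\sigma\rangle(\gamma^+)}{|\Gamma_\sigma|}.\tag{6.1}$$
Before terms are collected, there are at most $C^{n+1}$ of them. The denominators $|\det(1-D\gamma(\gamma^+)^{-1})|$ are at least $1$, because $\theta<\frac12$. By (5.5), each term is then bounded by $(Ce^{-s})^{n+1}$. So for large $s$ the total sum over $n$ converges absolutely, and we may regroup it by conjugacy classes.

By equivariance,
$$\langle F^nA\sigma,g^{-1}\gamma g\sigma\rangle(g^{-1}\gamma^+)=\langle F^nAg\sigma,\gamma g\sigma\rangle(\gamma^+).$$
As $g$ runs over $\langle\gamma\rangle\backslash\Gamma$, the element $g^{-1}\gamma g$ covers the class of $\gamma$ exactly $n_\gamma$ times. At the same time, $g\sigma$ covers each $\langle\gamma\rangle$-orbit in $\Gamma\sigma$ exactly $|\Gamma_\sigma|$ times. Thus (6.1) gives
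$$\Theta(\lambda)=\sum_{[\gamma]}\frac{w_\lambda(\gamma)}{n_\gamma}\sum_{n\ge m}\mathcal L_\gamma(F^nh\eta).$$
On the other hand,
$$\frac{\dot Z}{Z}=\sum_{[\gamma]}\frac{w_\lambda(\gamma)}{n_\gamma}\,\nu(\ell(\gamma)).$$
By Proposition 4.1, $\Theta+\dot Z/Z$ is a finite linear combination of the entire functions $w_\lambda(\gamma)$. ∎

**End of the proof of Theorem B.** Let $\nu$ run through a basis of $\mathfrak a^*$. By the two lemmas, $dZ/Z$ continues from $\Omega$ to a meromorphic one-form $\omega$ on $\mathfrak a^*_{\mathbb C}$. This form is closed, by analytic continuation.

On each ball $U$, the form $\omega-d\Delta/\Delta$ is holomorphic and closed. So it equals $dg$ for a holomorphic function $g$. The local meromorphic solutions of $dy=y\,\omega$ are therefore the constant multiples of $\Delta e^g$. Since $\mathfrak a^*_{\mathbb C}$ is simply connected, $Z$ continues to a global nonzero solution. This proves the meromorphic continuation and part 3.

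Formula (1.3) follows from (5.7) and Lemma 2.1(b), applied to the discrete valuation ring $(\mathcal O_{\lambda_0})_{\mathfrak p}$. ∎

## 7. Distributions and hyperfunctions

Let $E'$ be the tensor product of $E^*$ with the density bundle. A section is *flat* if it vanishes to infinite order at each point of $\Lambda$. Let $\mathcal W$ be the quotient of $C^\infty(B,E')$ by the flat sections. It is a Fréchet–Schwartz space. Its dual is the space of distribution sections of $E$ supported on $\Lambda$ [Hö, Theorem 2.3.3].

In the analytic setting, let $\mathcal A$ be the space of germs along $\Lambda$ of analytic sections of $E'$. It is the strong dual of a Fréchet–Schwartz space. Its dual is the space of hyperfunction sections of $E$ supported on $\Lambda$ [Sch]. The inclusion in Theorem C is the transpose of the natural map $\mathcal A\to\mathcal W$.

We use a standard consequence of the open mapping and closed range theorems (see [Ko]). Consider a bounded complex of Fréchet–Schwartz spaces and its strong dual. If either has finite-dimensional homology, then all differentials have closed range, and the two homologies are dual to each other.

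For $\mathcal M=\mathcal A$ or $\mathcal W$, the complex $(C_\bullet\otimes\mathcal M)_\Gamma$ computes $H_*(\Gamma,\mathcal M)$, and its dual is $\operatorname{Hom}_\Gamma(C_\bullet,\mathcal M')$. Theorem B, applied with $\beta=-\log|\det D\gamma|$ and $\lambda=0$, therefore gives
$$\dim H_p(\Gamma,\mathcal W)<\infty,\qquad H^p(\Gamma,\mathcal W')=H_p(\Gamma,\mathcal W)^*.\tag{7.1}$$
This step does not use analyticity. By the same duality, Theorem C will follow once we show that $H_*(\Gamma,\mathcal A)\to H_*(\Gamma,\mathcal W)$ is an isomorphism.

Let $B_{\mathbb C}$ be a complexification of $B$ to which $E'$ extends holomorphically. Each $\gamma$ extends to a neighbourhood of $B$, so $\Gamma$ acts on germs along $\Lambda$. Give $B_{\mathbb C}$ a Hermitian metric that extends the metric of $B$. Complexifying a linear map preserves its norm, so (H1) still holds.

Section 3.3 used only (H1) and smooth partitions of unity. We may therefore construct $F$ and $h$ over the ring of germs along $\Lambda$ of smooth functions on $B_{\mathbb C}$. We may also choose compactly supported representatives of the coefficients of $F$ that satisfy (5.3).

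Let $\mathcal E^j$ be the space of germs along $\Lambda$ of smooth $E'$-valued $(0,j)$-forms on $B_{\mathbb C}$. Let $\mathcal F^j\subset\mathcal E^j$ be the subspace of flat germs. With the differential $\bar\partial$, both form complexes of $\Gamma$-modules.

**Lemma 7.1.** *$H_*(\Gamma,\mathcal F^j)=0$ for all $j$.*

*Proof.* Write $\mathcal F=\mathcal F^j$. The chain map $1-F$ of $(C_\bullet\otimes\mathcal F)_\Gamma$ is null-homotopic. So it suffices to show that it is bijective.

Consider the surjection $\operatorname{pr}:\mathcal F^{\Sigma_p}\to(C_p\otimes\mathcal F)_\Gamma$ given by $(f_\sigma)\mapsto\sum\sigma\otimes f_\sigma$. It has the right inverse
$$\operatorname{av}(z\otimes f)_\tau=|\Gamma_\tau|^{-1}\sum_\gamma\langle z,\gamma\tau\rangle\,\gamma^{-1}\cdot f.$$
Put $\mathcal T=\operatorname{av}\circ F\circ\operatorname{pr}$. Explicitly,
$$(\mathcal Tf)_\tau=|\Gamma_\tau|^{-1}\sum_{\sigma,\gamma}\gamma^{-1}\cdot\big(\langle F\sigma,\gamma\tau\rangle f_\sigma\big).$$
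In general, $1-ab$ is invertible if $1-ba$ is. So it suffices to invert $1-\mathcal T$.

With the chosen representatives, $\mathcal T$ acts on compactly supported forms, and its range is supported in a fixed compact set. Let $|f|_{k,\varepsilon}$ be the $C^k$ norm of $f$ on the $\varepsilon$-neighbourhood of $\Lambda$. By (5.3),
$$|\mathcal Tf|_{k,\varepsilon}\le C_k|f|_{k,\varepsilon/2},\qquad\text{hence}\qquad\|\mathcal T^nf\|_{C^k}\le C_k^n\,|f|_{k,C2^{-n}}\quad(n\ge1).$$
If $f$ is flat, then $|f|_{k,\varepsilon}=O(\varepsilon^l)$ for every $l$. So $\sum_n\mathcal T^nf$ converges in $C^\infty$ to a flat form, and this series inverts $1-\mathcal T$ on flat forms.

If $f$ vanishes near $\Lambda$, then the series is finite and each term vanishes near $\Lambda$. So the inverse descends to germs. ∎

**Lemma 7.2.** *The complex $\mathcal E^\bullet$ is a resolution of $\mathcal A$. The complex $\mathcal E^\bullet/\mathcal F^\bullet$ is exact in positive degrees, and restriction to $B$ identifies its kernel in degree zero with $\mathcal W$.*

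*Proof.* By Grauert's theorem [Gr], every open subset of $B$ has a basis of Stein neighbourhoods in $B_{\mathbb C}$. Hence so does $\Lambda$. Dolbeault cohomology in positive degrees vanishes on Stein manifolds, which proves the first statement.

The second statement concerns global sections of fine sheaves on $B$, so it suffices to prove it locally. Take a holomorphic frame and coordinates $x+iy$ in which $B=\{y=0\}$. By Borel's lemma, Taylor expansion in $y$ identifies smooth sections modulo flat ones with $\mathcal W_{\rm loc}[[y]]$. Here $\mathcal W_{\rm loc}$ denotes smooth sections in $x$ modulo flat ones.

The automorphism $\exp(i\sum_ly_l\partial_{x_l})$ of $\mathcal W_{\rm loc}[[y]]$ preserves the constant term. It conjugates $\partial_{x_l}+i\partial_{y_l}$ to $i\partial_{y_l}$. So the complex is isomorphic to the formal de Rham complex in $y$ with coefficients in $\mathcal W_{\rm loc}$. The formal Poincaré lemma finishes the proof. ∎

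**Proof of Theorem C.** By Lemma 7.1, the map of bounded double complexes
$$(C_\bullet\otimes\mathcal E^\bullet)_\Gamma\to(C_\bullet\otimes\mathcal E^\bullet/\mathcal F^\bullet)_\Gamma$$
induces an isomorphism on total homology. The functors $(C_p\otimes\cdot)_\Gamma$ are exact. So by Lemma 7.2, this isomorphism is the natural map $H_*(\Gamma,\mathcal A)\to H_*(\Gamma,\mathcal W)$. ∎

## 8. Proof of Theorem A, and applications

**Proof of Theorem A.** Take $B=G/P$, $E=V(\sigma_0)\otimes\varphi$ and the Iwasawa cocycle. Then $E_s=V(\sigma_s)\otimes\varphi$. The map $D\gamma(\gamma^+)$ is conjugate to $\operatorname{Ad}(m_\gamma a_\gamma)|_{\bar{\mathfrak n}}$. Hence
$$|\det(1-D\gamma(\gamma^+)^{-1})|=e^{2\rho\ell(\gamma)}\det(1-\operatorname{Ad}(m_\gamma a_\gamma)|_{\bar{\mathfrak n}}).$$
Also $\operatorname{tr}(\gamma|E_{\gamma^+})=e^{\rho\ell(\gamma)}\operatorname{tr}\sigma(m_\gamma)\operatorname{tr}\varphi(\gamma)$. So (1.2) agrees with (1.1).

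Put $z=s-\lambda$ and $\mathcal O=\mathcal O_\lambda$. By Lemma 2.1(b), the finite complex in (5.7) is a direct sum of complexes $\mathcal O\xrightarrow{z^{a_i}}\mathcal O$ in degrees $p_i-1,p_i$. By Theorem B,
$$\operatorname{ord}_\lambda Z=\sum_i(-1)^{p_i+1}a_i=-\chi(\mathcal O_\lambda V).$$

The equivalence (5.7) is $\mathcal O$-linear, so we may tensor it with any $\mathcal O$-module. Tensoring with $\mathcal O/z^k$ computes the cohomology of $V_{\lambda,k}$. The $i$-th summand contributes dimension $\min(k,a_i)$ in each of the degrees $p_i-1$ and $p_i$. Hence
$$\chi(V_{\lambda,k})=0,\qquad-\chi_1(V_{\lambda,k})=\sum_i(-1)^{p_i+1}\min(k,a_i).$$
Tensoring with $\mathcal O[z^{-1}]/\mathcal O$ computes the cohomology of $V_{\lambda,+}$. The $i$-th summand contributes dimension $a_i$ in degree $p_i-1$ only. The condition on $k$ in part 2 means that $k\ge\max_i a_i$. Parts 1 and 2 follow.

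The module $V_{\lambda,k}$ consists of the distribution sections supported on $\Lambda$ of the analytic bundle $E\otimes\mathbb C[z]/z^k$, with the action multiplied by $e^{-(\lambda+z)\beta}$. Theorem C applies to this bundle. Cohomology of $\Gamma$ commutes with direct limits, because each $C_p$ is finitely generated and projective. This proves part 3. ∎

In particular, Patterson's uncorrected formula holds whenever $s-\lambda$ annihilates $H^*(\Gamma,\mathcal O_\lambda V)$.

### 8.1. Spectral description of the divisor in rank one

Let $G$ be linear of rank one, with symmetric space other than the Cayley plane. Let $\Gamma$ be torsion-free, convex cocompact and not cocompact. Take $\sigma$ irreducible and $\varphi$ trivial.

Olbrich [Ol, §1] defines a finite-dimensional space $E^+_\Lambda(\sigma_\lambda)$. It consists of the boundary values of the principal parts of Eisenstein series at $\lambda$. He also defines a class of *very special* parameters $\sigma_\lambda$. For real hyperbolic $n$-space, these come from the terms $V(F,p)$, $p\ge1$, of the BGG complexes of the irreducible finite-dimensional representations $F$ of $G$.

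Write $H^j$ for the cohomology of the hyperfunction analogue of $V_{\lambda,+}$. He proves the following [Ol, Theorems 1.1–1.3].

- If $\sigma_\lambda$ is not very special, then $H^0=E_\Lambda^+(\sigma_\lambda)$ and $H^j=0$ for $j\ge1$.
- For real hyperbolic $n$-space and $V(\sigma_\lambda)=V(F,p)$, with $1\le p\le n-1$ and $p\ne\frac{n-1}2$, one has $H^0/E_\Lambda^+(\sigma_\lambda)\cong H^{n-p}(\Gamma,F)$. Moreover, $H^j\cong H^{n-p+j}(\Gamma,F)$ for $j\ge1$.

Theorem A turns these computations into formulas for the divisor.

**Corollary 8.1.** *In the first case, $\operatorname{ord}_\lambda Z=\dim E_\Lambda^+(\sigma_\lambda)$. In particular, $Z$ can have poles only at very special parameters. In the second case,*
$$\operatorname{ord}_\lambda Z=\dim E_\Lambda^+(\sigma_\lambda)+\sum_{j\ge0}(-1)^j\dim H^{n-p+j}(\Gamma,F).$$

### 8.2. Free groups and surface groups in any rank

**Corollary 8.2.** *Assume (H1), (H2) and one of the following.*

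(a) *$\Gamma$ is virtually free.*

(b) *$\Gamma$ is a closed orientable surface group, and the vectors $\ell(\gamma)$ span a space of dimension at least two.*

*Then $Z$ is entire. Moreover, there is an analytic set $\mathcal N$ of codimension at least two, empty in case (a), such that*
$$\{Z=0\}\subset\{\lambda:H^0(\Gamma,V_\lambda)\ne0\}\subset\{Z=0\}\cup\mathcal N.$$

For a Zariski dense Hitchin group in $\mathrm{PSL}_n(\mathbb R)$ acting on the full flag manifold, $\ell$ is the Jordan projection. Its values span $\mathfrak a$ by Benoist's theorem [Be]. So (b) applies when $n\ge3$.

*Proof.* Let $\mathcal N=\{\lambda:H^2(\Gamma,V_\lambda)\ne0\}$. This set is analytic by Theorem B, and it is empty in case (a). In both cases $H^p(\Gamma,V_\lambda)=0$ for $p>2$.

In case (b), let $\lambda\in\mathcal N$. By (7.1) for the bundle $E_\lambda$ and Poincaré duality, $\mathcal W^\Gamma\cong H_2(\Gamma,\mathcal W)\neq0$. Take a nonzero invariant element. Let $k$ be the least order at which its jet does not vanish identically on $\Lambda$. This jet is a continuous invariant section of $S^kT^*B\otimes(E_\lambda)'$ over $\Lambda$. It vanishes nowhere, because $\Gamma$ acts minimally on $\Lambda$.

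Evaluating at $\gamma^+$ shows that $e^{-\lambda(\ell(\gamma))}$ is an eigenvalue of $\gamma$ on $(S^kT^*B\otimes E')_{\gamma^+}$. So $\lambda(\ell(\gamma))$ lies in a countable set that depends only on $\gamma$. Apply this to two elements with linearly independent $\ell(\gamma)$. It follows that $\mathcal N$ lies in a countable union of affine subspaces of codimension two.

Now let $\lambda_0\notin\mathcal N$. Over the local ring $\mathcal O_{\lambda_0}$, split off contractible summands from the finite complex until its differential vanishes at $\lambda_0$. The ranks of the remaining terms are then $\dim H^p(\Gamma,V_{\lambda_0})$. Since $\chi(V_{\lambda_0})=0$, what remains is a square matrix $D(\lambda)$ from degree $0$ to degree $1$. It has size $\dim H^0(\Gamma,V_{\lambda_0})$ and satisfies $D(\lambda_0)=0$.

By Theorem B, $Z$ is a unit times $\det D$. So $Z$ is holomorphic at $\lambda_0$, and it vanishes there exactly when $H^0(\Gamma,V_{\lambda_0})\neq0$.

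Since $\mathcal N$ has codimension at least two, $Z$ is entire, and $\{Z=0\}\setminus\mathcal N$ is dense in $\{Z=0\}$. The set where $H^0\neq0$ is closed, by Theorem B. The two inclusions follow. ∎
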